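\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\reach}{\mathsf{reach}}

\title{Hitting Directed Cycles in Almost Single-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textsc{Directed Feedback Vertex Set} problem asks, for a digraph with $n$ vertices and $m$ arcs and a parameter $k$, for at most $k$ vertices that hit all directed cycles.
Chen, Liu, Lu, O'Sullivan and Razgon solved it in $2^{O(k\log k)}\cdot n^{O(1)}$ time in 2008.
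Their algorithm tries all orderings of about $k$ vertices, and whether the resulting factor $\log k$ in the exponent is necessary has been a central question in parameterized algorithms since then.

We show that this factor can be replaced by the iterated logarithm: \textsc{Directed Feedback Vertex Set} can be solved deterministically in $2^{O(k\log^* k)}\cdot n(n+m)$ time and polynomial space, on all digraphs.
We obtain the same dependence on $k$ for \textsc{Directed Feedback Arc Set}, and time $2^{O(k(\log^* k+\log \ell))}\cdot n(n+m)$ for deleting $k$ vertices so that all strong components have at most $\ell$ vertices.

The main ingredient is a way to describe a suitable ordering, together with the cuts that enforce it, by $O(k\log^* k)$ bits.
It uses important cuts twice: to cut the digraph, as in earlier work, and to name whole blocks of the ordering cheaply.
\end{abstract}

\section{Introduction}

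Many vertex-deletion problems ask for $k$ vertices that hit all subgraphs isomorphic to a member of a fixed family $\mathcal{F}$.
If $\mathcal{F}$ is finite, this takes $2^{O(k)}\cdot n^{O(1)}$ time by branching.
Lokshtanov, Panolan, Saurabh, Xue and Zehavi~\cite{LPSXZ24} showed that $2^{O(k^c)}\cdot n^{O(1)}$ time, with $c<1$, suffices on a broad range of graph classes with small separators.
They raise the question of infinite families, and single out the family of all cycles as one to which their theorem is unlikely to extend.

For undirected cycles, single-exponential algorithms on general graphs have long been available; see~\cite{book}.
Recently, Kundu, Panolan, Saurabh, Xue and Zehavi~\cite{KPSXZ26} obtained $2^{o(k)}\cdot n^{O(1)}$ time both for finite families and for undirected cycles, assuming the newly announced subexponential algorithms for (counting) satisfiability.
Directed cycles have resisted even the first of these two steps.

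\begin{tcolorbox}[colback=gray!5!white,colframe=gray!75!black]
\textsc{Directed Feedback Vertex Set} (\textsc{DFVS}) \hfill \textbf{Parameter:} $k$\\[2pt]
\textbf{Input:} A digraph $D$ with $n$ vertices and $m$ arcs, and an integer $k$.\\[2pt]
\textbf{Goal:} Find a set $S\subseteq V(D)$ with $|S|\le k$ such that $D-S$ is acyclic, or report that there is none.
\end{tcolorbox}

The version in which arcs are deleted is \textsc{Directed Feedback Arc Set} (\textsc{DFAS}).
Chen, Liu, Lu, O'Sullivan and Razgon~\cite{CLLOR08} proved that both problems are fixed-parameter tractable, with running time $4^k k!\cdot n^{O(1)}$.
Lokshtanov, Ramanujan and Saurabh~\cite{LRS18} made the dependence on the input size linear, and Xiong and Xiao~\cite{XX25} lowered the dependence on $k$ to $2^{o(k)}k!$.
The factor $k!$ is present in all of these bounds.
To our knowledge, no algorithm with running time $2^{o(k\log k)}\cdot n^{O(1)}$ was known for general digraphs.

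\paragraph{Difficulty of avoiding the orderings.}
Iterative compression~\cite{RSV04} supplies a set of $k+1$ \emph{terminals} that meets every cycle.
A solution orders the terminals topologically, and once this ordering is known, a solution can be found with $4^k$ branches~\cite{CLLOR08}.
For many ordering problems, dynamic programming over subsets turns $k!$ into $2^k$.
This does not work directly here.
The arcs or vertices deleted for one terminal also serve the terminals handled later, and their positions depend on the order of the terminals handled so far, not just on the set of these terminals.

\paragraph{Other related work.}
Single-exponential time was known for a $2$-approximation~\cite{LMRSZ21}, and very recently Lokshtanov, Saurabh and Xue~\cite{LSX26} achieved it for exact solutions on planar digraphs.
Planar digraphs also admit a polynomial kernel~\cite{SX26}.
For the parameter treewidth, Bonamy et al.~\cite{BKNPSW18} showed that time $2^{o(t\log t)}\cdot n^{O(1)}$ would give a subexponential algorithm for 3-SAT.
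Generalizations of \textsc{DFVS} that hit only the cycles through given vertices, or that forbid subgraphs inside strong components, were studied in~\cite{CCHM15,GMM22,NRSS20}.

\subsection{Our result}

Let $\log^*$ denote the iterated logarithm.
Our main result is the following.

\begin{theorem}\label{thm-main}
\textsc{DFVS} can be solved in $2^{O(k\log^* k)}\cdot n(n+m)$ time, and \textsc{DFAS} can be solved in $2^{O(k\log^* k)}\cdot m(n+m)$ time.
Both algorithms are deterministic and use polynomial space.
\end{theorem}

The theorem is unconditional; in particular, it does not use any algorithm for satisfiability.
It shows that $k\log k$ is not the right exponent for \textsc{DFVS}, and that neither is $k\log\log k$, nor $k$ times any fixed iterate of the logarithm.
It stops short of $2^{O(k)}$, which remains open.
The constant in the exponent is large, so the improvement over $k!$ is an asymptotic one.

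The same method handles the directed form of \textsc{Component Order Connectivity}, one of the basic examples of subgraph hitting in~\cite{LPSXZ24}.
It improves the bound $2^{O(k(\log k+\log \ell))}\cdot n^{O(1)}$ of Neogi, Ramanujan, Saurabh and Sharma~\cite{NRSS20}.

\begin{theorem}\label{thm-coc}
Given a digraph $D$ and integers $k\ge 2$ and $\ell\ge 1$, one can find at most $k$ vertices whose deletion leaves only strong components with at most $\ell$ vertices, or report that there are none, in $2^{O(k(\log^* k+\log\ell))}\cdot n(n+m)$ time.
\end{theorem}

\subsection{Our framework and building blocks}

Both theorems come from an algorithm for the following problem.

\begin{tcolorbox}[colback=gray!5!white,colframe=gray!75!black]
\textsc{Terminal Cycle Hitting} \hfill \textbf{Parameter:} $K=k+|W|+1$\\[2pt]
\textbf{Input:} A digraph $D$, a set $W\subseteq V(D)$ of terminals, and an integer $k\ge 0$.\\[2pt]
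\textbf{Goal:} Find a \emph{solution}, that is, a set $F$ of at most $k$ arcs such that no terminal lies on a cycle of $D-F$, or report that there is none.
\end{tcolorbox}

\noindent
The framework has three steps.
\begin{enumerate}
\item[\textbf{1.}] Reduce the given problem to \textsc{Terminal Cycle Hitting} with $K=O(k)$.
\item[\textbf{2.}] Show that some solution can be decoded from a bit string of length $O(K\log^* K)$.
\item[\textbf{3.}] Decode every string of that length.
\end{enumerate}

Step~1 is iterative compression.
The new part is Step~2, which is the next theorem.
We write $|D|$ for the number of vertices plus the number of arcs of $D$.

\begin{theorem}\label{thm-advice}
There is a deterministic procedure that takes an instance $(D,W,k)$ of \textsc{Terminal Cycle Hitting} and a bit string of length $\beta=(9\log^* K+6)K$, runs in $K^{O(1)}\cdot|D|$ time, and either aborts or outputs a set of arcs.
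If the instance has a solution, then on at least one string the procedure outputs a solution.
\end{theorem}

Step~3 is then immediate.

\begin{corollary}\label{cor-terminal}
\textsc{Terminal Cycle Hitting} can be solved in $2^{O(K\log^* K)}\cdot|D|$ time and polynomial space.
The same holds for the variant in which one deletes at most $k$ non-terminal vertices instead of arcs.
\end{corollary}
\begin{proof}
Run the procedure of Theorem~\ref{thm-advice} on all $2^\beta$ strings, and test each output in linear time by computing strong components.
For the variant, replace each non-terminal $x$ by an arc $(x^-,x^+)$, where $x^-$ receives the arcs entering $x$ and $x^+$ the arcs leaving $x$.
Replace each original arc by $k+1$ parallel copies.
Deleting at most $k$ arcs leaves a copy of every original arc.
So a set of at most $k$ arcs is a solution exactly when the vertices $x$ for which it contains $(x^-,x^+)$ meet all cycles of $D$ through $W$.
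\end{proof}

\paragraph{Organization.}
Section~\ref{sec-overview} explains the ideas informally, and Section~\ref{sec-pre} fixes notation and recalls important cuts.
Section~\ref{sec-blocks} presents two subroutines, which Section~\ref{sec-branch} combines into a proof of Theorem~\ref{thm-advice}.
Theorems~\ref{thm-main} and~\ref{thm-coc} are derived in Section~\ref{sec-apps}.
Open problems are collected in Section~\ref{sec-conclusion}.

\section{Overview of our techniques}\label{sec-overview}

Think of an adviser who knows a solution $Z$ and wants to guide a decoder to an equally good solution with few bits.
Give each vertex a \emph{weight}: the number of arcs of $Z$ leaving it, plus one if it is a terminal.
The total weight is less than $K$.
The \emph{reach} of a terminal is the set of vertices reachable from it in $D-Z$.

In this language, the algorithm of Chen et al.~\cite{CLLOR08} works as follows.
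The adviser names a terminal $v$ whose reach contains no other terminal.
The arcs that leave this reach or return to $v$ all belong to $Z$.
They can be traded for an important cut, which is described by two bits per arc.
The decoder deletes this cut, discards the part of the digraph that it encloses, and continues.
All cuts together cost at most $2k$ bits.
The only expensive part of the advice is the names, at about $\log K$ bits per terminal.

\subsection{How to name many terminals at once}

Let $v$ be any terminal, and let $A$ be its reach, which may contain many other terminals.
Add a new vertex $t$ and an arc from every terminal to $t$.
The number of arcs leaving $A$ is now at most the weight $M$ of $A$.
Hence $A$ lies inside the source side of an important $(v,t)$-cut of size at most $M$, which can be described by $2M$ bits.
Every terminal on that side contributes its own arc to the cut, so there are at most $M$ of them.
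With one more bit for each, the decoder learns exactly which terminals lie in $A$.
So, once $v$ is known, all terminals in its reach cost a constant number of bits per unit of weight.

Nothing is deleted in this step, and the cut need not be part of any good solution.
It only serves as a short name for a set.
Important cuts have been used before to control which terminals can be reached after few deletions, for instance in the anti-isolation lemma (see~\cite{PW18}) and by Anand, Lee, Li and Saranurak~\cite{ALLS25}.

\subsection{How to arrive at the iterated logarithm}

Call a terminal \emph{heavy} if its reach has weight more than $\log K$, and \emph{light} otherwise.
The adviser names a heavy terminal $v$ such that all other terminals in its reach are light.
The name costs $\log K$ bits, which is at most one bit per unit of weight in the reach of $v$.
Next, the adviser tells the decoder which terminals lie in this reach.
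The decoder takes them in any order, without needing their names, and clears the reach of each one recursively.
Finally it handles $v$.

Each recursive task has weight at most $\log K$, and its terminals can again be identified at a constant cost per unit of weight.
Inside such a task a name costs only $\log\log K$ bits, and the same scheme applies with this threshold.
After $\log^* K$ rounds the tasks have constant weight.
Every round spends $O(1)$ bits per unit of weight, which gives $O(K\log^* K)$ bits in total.
Recursion on blocks of logarithmic size is a classical source of $\log^*$ bounds; see, e.g.,~\cite{AS87}.

One point needs care.
The accounting requires that the reach of $v$, once paid for, really disappears.
But an important cut may enclose more than the reach it replaces.
Discarding the enclosed part may then disconnect a piece of the reach of $v$ from $v$.
This piece would survive, and could be paid for again and again.
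However, every surviving piece is entered through an arc that the decoder has already deleted.
So the adviser spends one bit on each such arc to point at the survivors, and one further important cut disposes of all of them.

\section{Preliminaries}\label{sec-pre}

\paragraph{Basic notation.}
Digraphs may have parallel arcs and loops.
Paths and cycles are directed, and a loop counts as a cycle.
Every vertex is reachable from itself.
We fix an ordering of the vertices and of the arcs, to which the word ``first'' refers.
Logarithms are binary.
Let $\tau_0=1$ and $\tau_{i+1}=2^{\tau_i}$, and let $\log^* x$ be the least $i$ with $\tau_i\ge x$.

\paragraph{Cuts.}
For a digraph $H$ and $A\subseteq V(H)$, let $d_H(A)$ be the number of arcs from $A$ to $V(H)\setminus A$.
This function is submodular:
\[
d_H(A\cup B)+d_H(A\cap B)\le d_H(A)+d_H(B).
\]
For disjoint $X,Y\subseteq V(H)$, an \emph{$(X,Y)$-cut} is a set $S$ with $X\subseteq S\subseteq V(H)\setminus Y$.
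Let $\lambda_H(X,Y)$ be the minimum of $d_H(S)$ over these cuts.
By submodularity, one minimum cut contains all the others; we call it the \emph{farthest} minimum cut.
Using augmenting paths, in $O(K|H|)$ time one can compute it or find that $\lambda_H(X,Y)>K$.

\paragraph{Advice.}
Our procedures are deterministic and read a common bit string, the \emph{advice}, from left to right.
An execution aborts if the advice runs out, if a minimum cut has value more than $K$, or if an instruction is meaningless, for example because an index is out of range or $X$ meets $Y$.
None of this happens in the executions that we construct below.

\paragraph{Important cuts.}
Algorithm~\ref{alg-enclose} is the usual branching procedure for important cuts, due to Marx~\cite{Marx06} and Chen, Liu and Lu~\cite{CLL09}, with its branches selected by the advice; see also~\cite{CLLOR08} and~\cite[Chapter~8]{book}.
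It works on its own copy of $H$.
We include the proof because we need the statement in this exact form.

\begin{algorithm}[h]
\caption{\textsc{Enclose}$(H,X,Y)$}\label{alg-enclose}
\begin{algorithmic}[1]
\While{some vertex of $Y$ is reachable from $X$ in $H$}
  \State $X\gets$ the farthest minimum $(X,Y)$-cut of $H$
  \State $e\gets$ the first arc leaving $X$
  \If{the next bit is $0$} delete $e$ from $H$
  \Else{} add the head of $e$ to $X$
  \EndIf
\EndWhile
\State \textbf{return} the set of vertices reachable from $X$ in $H$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem-enclose}
Let $A$ be an $(X,Y)$-cut of $H$ with $d_H(A)\le K$, and suppose that every vertex of $A$ is reachable from $X$ in $H[A]$.
There is an advice string of length at most $2d_H(A)$ on which $\textsc{Enclose}(H,X,Y)$ returns an $(X,Y)$-cut $R$ with $A\subseteq R$ and $d_H(R)\le d_H(A)$.
\end{lemma}
\begin{proof}
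Let $\lambda=\lambda_H(X,Y)$, so $\lambda\le d_H(A)\le K$.
We show by induction on the nonnegative integer $2d_H(A)-\lambda$ that this many bits suffice.
If $\lambda=0$, no bit is read.
The returned set contains $A$, avoids $Y$, and has no outgoing arc.

Suppose that $\lambda>0$.
Let $S$ be the farthest minimum cut, let $e$ be the first arc leaving it, and let $b$ be the head of $e$.
Put $A'=A\cup S$.
As $A\cap S$ is an $(X,Y)$-cut, submodularity gives
\[
d_H(A')\le d_H(A)+d_H(S)-d_H(A\cap S)\le d_H(A).
\]
Also, $A'$ avoids $Y$, and all its vertices are reachable from $S$ in $H[A']$.

If $b\notin A'$, we supply the bit $0$.
The procedure continues with $H'=H-e$ and the source set $S$.
Here $H'[A']=H[A']$, $d_{H'}(A')=d_H(A')-1$, and $\lambda_{H'}(S,Y)\ge\lambda-1$.
So the measure has dropped by at least one.
By induction, the procedure returns a cut $R\supseteq A'$ with $d_{H'}(R)\le d_H(A')-1$, and hence $d_H(R)\le d_H(A)$.

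If $b\in A'$, we supply the bit $1$.
Since $S$ contains every minimum $(X,Y)$-cut, we have $\lambda_H(S\cup\{b\},Y)\ge\lambda+1$.
Again the measure has dropped, and induction applied to $A'$ finishes the proof.
\end{proof}

\section{Identifying and removing}\label{sec-blocks}

Let $(D,W,k)$ be an instance of \textsc{Terminal Cycle Hitting}.
Add a new terminal $r$, the \emph{root}, with an arc to every old terminal.
The root lies on no cycle, so solutions of the old instance remain solutions.
Throughout Sections~\ref{sec-blocks} and~\ref{sec-branch}, $D$ and $W$ denote the enlarged digraph and terminal set.
The value of $K$ is unchanged, so now $K=k+|W|$.

The decoder keeps two global variables: a set $L\subseteq V(D)$ of \emph{live} vertices, which only shrinks, and a set $F$ of \emph{collected} arcs, which only grows.

For the analysis we fix a solution $Z$, which is unknown to the decoder and never changes.
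For $A\subseteq V(D)$, let $z(A)$ be the number of arcs of $Z$ with tail in $A$, and define the \emph{weight}
\[
\mu(A)=z(A)+|A\cap W|.
\]
Both $z$ and $\mu$ are additive, and $\mu(V(D))\le K$.
For $X\subseteq L$, let $\reach_L(X)$ be the set of vertices reachable from $X$ in $D[L]-Z$.
We abbreviate $\reach_L(\{v\})$ to $\reach_L(v)$.

\begin{fact}\label{fact-reach}
Let $X\subseteq L$ and $L'\subseteq L$.
\begin{enumerate}
\item[\textnormal{(a)}] Every arc of $D[L]$ leaving $\reach_L(X)$ belongs to $Z$.
\item[\textnormal{(b)}] If $X'\subseteq L'\cap\reach_L(X)$, then $\reach_{L'}(X')\subseteq L'\cap\reach_L(X)$.
\item[\textnormal{(c)}] If $u,v$ are distinct terminals and $u\in L'\cap\reach_L(v)$, then $v\notin\reach_{L'}(u)$.
\end{enumerate}
\end{fact}
\begin{proof}
Parts (a) and (b) follow from the definition.
If (c) failed, then $v$ would lie on a cycle of $D-Z$.
\end{proof}

Algorithm~\ref{alg-blocks} defines two subroutines.
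The first only gathers information.
The second is the only place where $L$ and $F$ change.

\begin{algorithm}[h]
\caption{The subroutines \textsc{Identify} and \textsc{Remove}}\label{alg-blocks}
\begin{algorithmic}[1]
\Function{Identify}{$v$}
  \State $H\gets D[L]$ with a new vertex $t$ and a new arc $(w,t)$ for every $w\in W\cap L$
  \State $R\gets\textsc{Enclose}(H,\{v\},\{t\})$
  \State read one bit for each terminal in $R$
  \State \textbf{return} the set of terminals whose bit is $1$
\EndFunction
\Statex
\Procedure{Remove}{$X$}
  \State $H\gets D[L]$ with a new vertex $t$, and with every arc entering a terminal redirected to $t$
  \State $R\gets\textsc{Enclose}\bigl(H,\,X,\,\{t\}\cup((W\cap L)\setminus X)\bigr)$
  \State add to $F$ every arc of $D[L]$ with tail in $R$ and head in $(L\setminus R)\cup(W\cap L)$
  \State $L\gets L\setminus R$
\EndProcedure
\end{algorithmic}
\end{algorithm}

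\begin{lemma}\label{lem-identify}
Let $v\in L$ and $A=\reach_L(v)$.
There is an advice string of length at most $3\mu(A)$ on which $\textsc{Identify}(v)$ returns $A\cap W$.
\end{lemma}
\begin{proof}
The arcs of $H$ leaving $A$ are the $|A\cap W|$ arcs to $t$ and, by Fact~\ref{fact-reach}(a), at most $z(A)$ arcs of $D[L]$.
Hence $d_H(A)\le\mu(A)\le K$.
Every vertex of $A$ is reachable from $v$ in $H[A]$.
By Lemma~\ref{lem-enclose}, at most $2\mu(A)$ bits yield a set $R\supseteq A$ with $t\notin R$ and $d_H(R)\le\mu(A)$.
Each terminal $w\in R$ contributes the arc $(w,t)$ to $d_H(R)$, so $|R\cap W|\le\mu(A)$.
Thus at most $\mu(A)$ further bits select $A\cap W$.
\end{proof}

Call $X\subseteq L$ \emph{ready} if either $\reach_L(X)$ contains no terminal, or $X=\{v\}$ for a terminal $v$ and $v$ is the only terminal in $\reach_L(v)$.
The empty set is ready.
The next lemma is the pushing argument of~\cite{CLLOR08}.

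\begin{lemma}\label{lem-remove}
Let $X$ be ready and $A=\reach_L(X)$.
There is an advice string of length at most $2z(A)$ on which $\textsc{Remove}(X)$ removes a set $R$ with $A\subseteq R$ and $R\cap W=A\cap W$, and collects at most $z(A)\le z(R)$ arcs.
\end{lemma}
\begin{proof}
Since $X$ is ready, $A\cap W=X\cap W$.
So $A$ is an $(X,Y)$-cut of $H$, where $Y=\{t\}\cup((W\cap L)\setminus X)$.
A shortest path from $X$ to a vertex of $A$ in $D[L]-Z$ stays in $A$ and uses no arc that enters a terminal.
It is therefore a path of $H[A]$.

An arc of $H$ leaving $A$ comes from an arc of $D[L]$ that either leaves $A$ or goes from $A$ to a terminal in $A$.
In the first case the arc is in $Z$ by Fact~\ref{fact-reach}(a).
In the second case $X=\{v\}$ and the arc enters $v$.
It is again in $Z$, since otherwise $v$ would lie on a cycle of $D-Z$.
Thus $d_H(A)\le z(A)$.

By Lemma~\ref{lem-enclose}, at most $2z(A)$ bits yield an $(X,Y)$-cut $R\supseteq A$ with $d_H(R)\le z(A)$.
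As $R$ avoids $Y$, it has the same terminals as $A$.
The collected arcs correspond exactly to the arcs of $H$ leaving $R$.
\end{proof}

\begin{observation}\label{obs-sound}
Start with $L=V(D)$ and perform any sequence of calls to \textsc{Remove}.
If no terminal is live at the end, then $F$ contains an arc of every cycle through a terminal.
\end{observation}
\begin{proof}
Let $Q$ be such a cycle, and let $R$ be the first removed set that meets $Q$.
Just before $R$ is removed, $Q$ is a cycle of $D[L]$.
If $Q$ has a vertex outside $R$, then it has an arc from $R$ to $L\setminus R$.
Otherwise it has an arc from $R$ to a terminal.
In both cases that arc is collected.
\end{proof}

\section{Decoding a solution from short advice}\label{sec-branch}

This section proves Theorem~\ref{thm-advice}.

\subsection{The decoding algorithm}

The decoder is Algorithm~\ref{alg-decode}.
The purpose of $\textsc{Clear}(v)$ is to remove all of $\reach_L(v)$, and no terminal outside this set.
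It identifies the terminals concerned, clears those other than $v$ recursively, and removes $v$.
Its last three lines remove the pieces of the reach that were cut off from $v$ along the way.
In the loop, the next terminal is chosen either \emph{by default}, which costs one bit, or \emph{by name}.

\begin{algorithm}[h]
\caption{\textsc{Decode}$(D,W,k)$}\label{alg-decode}
\begin{algorithmic}[1]
\State $L\gets V(D)$ and $F\gets\emptyset$
\State $\textsc{Clear}(r)$
\State \textbf{return} the arcs of $F$ whose tail is not $r$
\Statex
\Procedure{Clear}{$v$}
  \State $L_0\gets L$ and $U\gets\textsc{Identify}(v)$\label{line-id}
  \While{$(U\cap L)\setminus\{v\}\neq\emptyset$}
    \If{the next bit is $0$}\label{line-flag}
      \State $u\gets$ the first vertex of $(U\cap L)\setminus\{v\}$ \Comment{by default}
    \Else
      \State $u\gets$ the vertex of $U$ indexed by the next $\lceil\log|U|\rceil$ bits\label{line-name} \Comment{by name}
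    \EndIf
    \State $\textsc{Clear}(u)$
  \EndWhile
  \State $\textsc{Remove}(\{v\})$\label{line-v}
  \State $N\gets$ the set of vertices in $L$ with an in-neighbor in $L_0\setminus L$
  \State read one bit for each vertex of $N$, and let $X$ be the set of those whose bit is $1$\label{line-N}
  \State $\textsc{Remove}(X)$\label{line-X}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

Consider a call $\textsc{Clear}(v)$, where $v$ is a live terminal.
We write $L_0$ for the live set at its start, and put $A=\reach_{L_0}(v)$.
We write $B$ for the set of all vertices removed during the call, including its recursive calls.

\begin{definition}[faithful executions]
An execution of $\textsc{Clear}(v)$ is \emph{faithful} if
\begin{itemize}
\item \textsc{Identify} and \textsc{Remove} receive the advice given by Lemmas~\ref{lem-identify} and~\ref{lem-remove};
\item every terminal $u$ chosen in the loop belongs to $(U\cap L)\setminus\{v\}$, and the execution of $\textsc{Clear}(u)$ is faithful; and
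\item the set $X$ in line~\ref{line-N} is $N\cap A$.
\end{itemize}
\end{definition}

Note that the choice of $u$ is left free.
We first show that every choice is correct, and then find a cheap one.

\begin{lemma}\label{lem-correct}
Whichever terminals are chosen in the loops, the rules above can always be followed; in particular, \textsc{Remove} is only applied to ready sets.
A faithful execution of $\textsc{Clear}(v)$ terminates, and it satisfies $A\subseteq B$ and $B\cap W=A\cap W$.
\end{lemma}
\begin{proof}
We use induction on $|A\cap W|$.
Line~\ref{line-id} sets $U=A\cap W$.
Let $u\in(U\cap L)\setminus\{v\}$ be chosen in the loop.
By Fact~\ref{fact-reach}(b) and~(c), we have $\reach_L(u)\subseteq A\setminus\{v\}$.
So induction applies to $\textsc{Clear}(u)$.
This call removes $u$, and every terminal that it removes is in $U\setminus\{v\}$.
Hence the loop ends, and at that point the terminals removed so far are exactly those of $U\setminus\{v\}$.

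In line~\ref{line-v} we have $\reach_L(v)\subseteq A\cap L$, and $v$ is the only terminal in $A\cap L$.
So $\{v\}$ is ready.
After this line, $A\cap L$ contains no terminal.

It remains to consider line~\ref{line-X}, where $X=N\cap A$.
We claim that
\[
\reach_L(X)=A\cap L.
\]
The left side is contained in the right side by Fact~\ref{fact-reach}(b).
Conversely, let $x\in A\cap L$.
Take a path from $v$ to $x$ in $D[L_0]-Z$; all its vertices are in $A$.
Its first vertex is no longer live, and its last vertex is live.
Let $y$ be the successor of the last vertex on the path that is not live.
Then $y\in N\cap A$, and the part of the path from $y$ to $x$ lies in $D[L]-Z$.
This proves the claim.

Thus $X$ is ready, and line~\ref{line-X} removes all of $A\cap L$ and no terminal.
\end{proof}

We count the bits read inside \textsc{Remove} separately, at the end.
The \emph{cost} of an execution of $\textsc{Clear}(v)$ is the number of all other bits that it reads, including those of its recursive calls.
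Its \emph{overhead} is the number of bits read in lines~\ref{line-id}, \ref{line-flag} and~\ref{line-N} of the call itself.
So the cost is the sum of the overhead, the lengths of the names read in line~\ref{line-name}, and the costs of the calls $\textsc{Clear}(u)$ in the loop.

\begin{observation}\label{obs-overhead}
A faithful execution of $\textsc{Clear}(v)$ has overhead at most $4\mu(B)$.
\end{observation}
\begin{proof}
Line~\ref{line-id} reads at most $3\mu(A)\le3\mu(B)$ bits, as $A\subseteq B$.
Each iteration of the loop removes a terminal, so line~\ref{line-flag} reads at most $|B\cap W|$ bits in total.

Each vertex of $N$ is the head of an arc whose tail was removed during the call.
The head stayed live when the tail was removed, so this arc was collected at that moment.
The sets removed during the call are disjoint subsets of $B$.
By Lemma~\ref{lem-remove}, at most $z(B)$ arcs are collected during the call.
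Hence $|N|\le z(B)$, and the overhead is at most $3\mu(B)+|B\cap W|+z(B)=4\mu(B)$.
\end{proof}

For a live terminal $u$, define $\omega_L(u)=\mu(\reach_L(u))$.
By Fact~\ref{fact-reach}(b), this number can only decrease as $L$ shrinks.
The following lemma is the heart of the proof.

\begin{lemma}\label{lem-cost}
Let $i\ge0$, and consider a call $\textsc{Clear}(v)$ with $L_0$, $A$ and $B$ as above.
\begin{enumerate}
\item[\textnormal{(I$_i$)}] If $\omega_{L_0}(v)\le\tau_i$, then the call has a faithful execution of cost at most $(9i+4)\,\mu(B)$.
\item[\textnormal{(II$_i$)}] If $\omega_{L_0}(u)\le\tau_i$ for every terminal $u\in A\setminus\{v\}$, then the call has a faithful execution of cost at most $(9i+8)\,\mu(B)$.
\end{enumerate}
In both statements, $B$ is the set removed by the execution in question.
\end{lemma}
\begin{proof}
For a terminal $u$ chosen in the loop, let $B_u$ be the set removed by $\textsc{Clear}(u)$.
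These sets are disjoint subsets of $B$, so $\sum_u\mu(B_u)\le\mu(B)$.

\medskip\noindent\emph{Statement \textnormal{(I$_0$)} holds.}
If $\mu(A)\le1$, then $v$ is the only terminal in $A$.
The loop is skipped, so the cost equals the overhead, which is at most $4\mu(B)$ by Observation~\ref{obs-overhead}.

\medskip\noindent\emph{Statement \textnormal{(I$_i$)} implies \textnormal{(II$_i$)}.}
Always choose $u$ by default.
At that moment $\omega_L(u)\le\omega_{L_0}(u)\le\tau_i$, so we can execute $\textsc{Clear}(u)$ according to (I$_i$).
The call itself reads no names, and its cost is at most
\[
4\mu(B)+\sum_u(9i+4)\,\mu(B_u)\le(9i+8)\,\mu(B).
\]

\noindent\emph{Statements \textnormal{(I$_i$)} and \textnormal{(II$_i$)} imply \textnormal{(I$_{i+1}$)}.}
Suppose that $\mu(A)\le\tau_{i+1}$.
Then $|U|\le\tau_{i+1}=2^{\tau_i}$, so a name has at most $\tau_i$ bits.
At the start of an iteration of the loop, call a terminal $u\in(U\cap L)\setminus\{v\}$ \emph{heavy} if $\omega_L(u)>\tau_i$.

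If no terminal is heavy, choose $u$ by default and execute $\textsc{Clear}(u)$ according to (I$_i$).
This costs at most $(9i+4)\,\mu(B_u)$.

Otherwise, choose by name a heavy terminal $u$ for which $|\reach_L(u)|$ is minimum.
Let $u'\ne u$ be a terminal in $\reach_L(u)$.
By Fact~\ref{fact-reach}(b) and~(c), $u'$ belongs to $(U\cap L)\setminus\{v\}$, and $\reach_L(u')\subseteq\reach_L(u)\setminus\{u\}$.
By the choice of $u$, the terminal $u'$ is not heavy.
We can therefore execute $\textsc{Clear}(u)$ according to (II$_i$), at cost at most $(9i+8)\,\mu(B_u)$.
Lemma~\ref{lem-correct} gives $\reach_L(u)\subseteq B_u$, where $L$ is the live set before this call.
So $\mu(B_u)>\tau_i$, and the name of $u$ has fewer than $\mu(B_u)$ bits.
The name and the call together cost at most $(9i+9)\,\mu(B_u)$.

Adding up the iterations and the overhead, the total cost is at most
\[
4\mu(B)+\sum_u(9i+9)\,\mu(B_u)\le\bigl(9(i+1)+4\bigr)\,\mu(B).\qedhere
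\]
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm-advice}}

\paragraph{Existence of good advice.}
Suppose that the original instance has a solution $Z$, and let $i=\log^* K$.
At the start we have $\omega_L(r)\le K\le\tau_i$.
By Lemma~\ref{lem-cost}, $\textsc{Clear}(r)$ has a faithful execution of cost at most $(9i+4)K$.

The sets removed in this execution are pairwise disjoint.
By Lemma~\ref{lem-remove}, all calls to \textsc{Remove} together read at most $2|Z|\le2K$ bits and collect at most $|Z|\le k$ arcs.
So the whole execution reads at most $(9i+6)K=\beta$ bits, and we pad the advice to length $\beta$ arbitrarily.

The arcs leaving $r$ are not in $Z$, so initially every terminal is in $\reach_L(r)$.
By Lemma~\ref{lem-correct}, no terminal is live at the end.
By Observation~\ref{obs-sound}, $F$ meets every cycle through a terminal.
Arcs with tail $r$ lie on no cycle, so the output is a solution of the original instance.

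\paragraph{Running time.}
Let the advice be an arbitrary string of length $\beta$.
Every call to \textsc{Clear} except the first is preceded by its own bit in line~\ref{line-flag}, so there are at most $\beta+1$ calls.
Each of them invokes \textsc{Enclose} three times, apart from recursion.
Every completed iteration of the loop in \textsc{Enclose} reads a bit.
So there are $O(\beta)$ minimum cut computations, each taking $O(K|D|)$ time, and $O(\beta)$ other steps that take linear time.
The total is $K^{O(1)}\cdot|D|$.
This proves Theorem~\ref{thm-advice}.

\section{Cycle hitting algorithms}\label{sec-apps}

It remains to carry out Step~1 of the framework.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
For \textsc{DFVS}, insert the vertices one at a time, and maintain a feedback vertex set of size at most $k$ of the digraph $D'$ induced by the vertices inserted so far.
If some $D'$ has no such set, then neither does $D$.
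After an insertion, the old set together with the new vertex is a feedback vertex set $W_0$ of $D'$ with $|W_0|\le k+1$.

Try every $Q\subseteq W_0$ with $|Q|\le k$ as the intersection of the new set with $W_0$.
Every cycle of $D'-Q$ passes through $W=W_0\setminus Q$.
So what remains is to find at most $k-|Q|$ non-terminal vertices that meet all cycles of $D'-Q$ through $W$.
This is the vertex variant in Corollary~\ref{cor-terminal}, with $K\le2k+2$.
There are at most $n\cdot2^{k+1}$ such calls, which gives the claimed time.

For \textsc{DFAS}, insert the arcs one at a time.
After an insertion we have a feedback arc set of size at most $k+1$.
The set $W$ of its tails meets every cycle.
So a single call to Corollary~\ref{cor-terminal} finds a feedback arc set of size at most $k$ if there is one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-coc}]
Call a vertex set \emph{feasible} if its deletion leaves only strong components with at most $\ell$ vertices.
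As in the previous proof, we insert the vertices one at a time and guess the intersection of the new feasible set with the old one.
It then suffices to solve the following task, where we write $D$ for the current digraph.
We are given a feasible set $W$ with $|W|\le k+1$ and a budget $k'\le k$.
We must find a feasible set of size at most $k'$, provided that there is such a set $S$ disjoint from $W$.
Every candidate is tested for feasibility, so we only need to follow the correct guesses.

\medskip\noindent\emph{Finding the components of the terminals.}
An \emph{ear} of a vertex set $C$ is a path or cycle that starts and ends in $C$ and has at least one internal vertex, all of them outside $C$.
We keep a set $S_0\subseteq S$, initially empty.
For each $w\in W$ whose strong component in $D-S$ has not been found yet, start with $C=\{w\}$ and repeat the following step.
Find a shortest ear of $C$ in $D-S_0$, and stop if there is none or if it has more than $\ell-|C|$ internal vertices.
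Otherwise, guess whether the ear meets $S$.
If it does, guess one of its internal vertices that lies in $S$, and add this vertex to $S_0$.
If it does not, add its internal vertices to $C$.

The set $C$ stays strongly connected in $D-S$, so it lies in the strong component $C_w$ of $w$ in $D-S$.
If $C\ne C_w$, then $C_w$ contains an ear of $C$ with at most $|C_w|-|C|\le\ell-|C|$ internal vertices, and this ear avoids $S_0$.
So the process stops with $C=C_w$.

In total, at most $(k+1)(\ell-1)$ steps enlarge a set $C$, and at most $k$ steps enlarge $S_0$.
The guesses are thus determined by at most $k$ pairs, each consisting of a step number below $(k+1)\ell$ and one of at most $\ell$ positions on an ear.
The number of possibilities is at most
\[
\sum_{j\le k}\binom{(k+1)\ell^2}{j}\le(2e\ell^2)^k,
\]
and each is processed in $O(k\ell(n+m))$ time.

\medskip\noindent\emph{Hitting the remaining cycles.}
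Delete $S_0$, and contract each distinct set $C_w$ to a single terminal, discarding the arcs inside it.
The sets $C_w$ are strong components of $D-S$.
Hence $S\setminus S_0$ consists of non-terminals and meets every cycle through a contracted terminal.
So Corollary~\ref{cor-terminal} finds a set $S_1$ of at most $k'-|S_0|$ non-terminals with this property.

In $D-(S_0\cup S_1)$, each $C_w$ is strongly connected and has no ear, so it is a strong component, and it has at most $\ell$ vertices.
Every other strong component avoids $W$, so it has at most $\ell$ vertices because $W$ is feasible.
Thus $S_0\cup S_1$ is feasible and has size at most $k'$.
Multiplying the numbers of guesses by the time bound of Corollary~\ref{cor-terminal} gives the claimed running time.
\end{proof}

\section{Conclusion and open problems}\label{sec-conclusion}

We have shown that the directed cycles of an arbitrary digraph can be hit with $k$ vertices or arcs in $2^{O(k\log^* k)}\cdot n^{O(1)}$ time.
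The algorithm still handles the terminals in a topological order.
The saving comes from the fact that the cuts of the digraph allow such an order to be described by far fewer than $\log k!$ bits.

The main open problem is to reach $2^{O(k)}\cdot n^{O(1)}$ time.
In our proof, the factor $\log^* k$ arises because a terminal or a solution arc is paid for anew on each level of the recursion.
Removing it seems to require a way to reuse, inside a block, the bits that identified the enclosing block.
A second question is whether the same dependence on $k$ can be achieved for hitting a finite family of rooted digraphs inside strong components, the general problem of~\cite{NRSS20}.
Finally, we have not optimized the dependence on the input size.
One run of the decoder takes linear time for fixed $K$, and the method of~\cite{LRS18} is the natural candidate for removing the extra factor $n$ caused by iterative compression.

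\end{document}
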